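\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{lmm}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{theorem-non}{Theorem}
\newtheorem*{corollary-non}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{context}[subsection]{Context}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rank}{rank}
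\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Spec}{Spec}

\title{On the ranks of consecutive terms in free resolutions\\ and in Koszul dg modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a nonzero finitely generated module of grade $g$ over a Noetherian local ring. We prove that every interval of length $k$ in $[0,g]$ contains an index at which the Betti number of $M$ exceeds $\frac14\,2^{\sqrt[3]{k}/25}$. This is a superpolynomial lower bound, in the direction of the Buchsbaum--Eisenbud--Horrocks conjecture, which holds in every part of the resolution and needs no grading and no hypothesis on the ring. The same bound holds for the dg modules over the Koszul algebra of a regular sequence of length $n$ which are concentrated in $n+1$ degrees, and for complete resolutions.
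\end{abstract}
\tableofcontents

\section*{Introduction}
Let $B$ be a Noetherian local ring, let $\underline{f}=(f_1,\dots,f_n)$ be a regular sequence and let $K(B,\underline{f})$ be its Koszul algebra. M.~Pippi showed in \cite{pip19} that, up to retracts, the objects of the dg category of relative singularities $\mathbf{Sing}(B,\underline{f})$ are represented by $K(B,\underline{f})$-dg modules
\[
0\to F_n\to\dots\to F_1\to F_0\to 0
\]
whose terms are free $B$-modules of finite rank. For $n=1$ these are the matrix factorizations of $f_1$. This bounds the length of a representative, and leads one to ask how small its terms can be.

Such a dg module, if it is not acyclic, is a free resolution of a $B$-module of grade $n$. The question is thus a case of the problem of D.~Buchsbaum, D.~Eisenbud and G.~Horrocks (see \cite{be77}, \cite{har79}), which predicts that $\rank F_j\geq\binom{n}{j}$. These inequalities are known for multigraded modules \cite{cha91}, for modules killed by the square of the maximal ideal of a regular ring \cite{cha97} and for graded modules of small regularity \cite{erm10}, among others. Their sum, $\sum_j\rank F_j\geq 2^n$, was proved for large classes of rings by M.~Walker \cite{wal17} and by K.~VandeBogert and M.~Walker \cite{vw25}; see \cite{van26} for its extension to complexes in characteristic two. The total rank, however, does not say where the large terms are. At a prescribed place in the resolution of an arbitrary module, the basic tool has remained the syzygy theorem of E.~G.~Evans and P.~Griffith \cite{eg81}, which gives a linear bound.

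We show that large terms occur throughout the resolution. Recall that the grade of a module is the maximal length of a regular sequence in its annihilator, and put
\[
\Phi(k):=\tfrac14\,2^{\sqrt[3]{k}/25}.
\]

\begin{theorem-non}{\textup{(\ref{resolutions})}}
Let $M$ be a nonzero finitely generated module of grade $g$ over a Noetherian local ring, and let $F$ be a resolution of $M$ by free modules of finite rank. If $0\leq i<i+k\leq g$, then
\[
\max_{i\leq j\leq i+k}\rank F_j>\Phi(k).
\]
\end{theorem-non}

For instance, every interval of length at least $(\log g)^4$ in $[0,g]$ contains a Betti number larger than any fixed power of $g$, once $g$ is large. The ring may be singular or of mixed characteristic, and $M$ may have infinite projective dimension. We know of no earlier superpolynomial bound for a prescribed interval, even for graded modules of finite length over a polynomial ring.

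There are two applications to categories of singularities, one for each of the usual ways of representing their objects.

\begin{corollary-non}{\textup{(\ref{koszul})}}
Let $F$ be a $K(B,\underline{f})$-dg module as above which is not acyclic. For $1\leq k\leq n$, any $k+1$ consecutive terms among $F_0,\dots,F_n$ include one of rank greater than $\Phi(k)$.
\end{corollary-non}

\begin{theorem-non}{\textup{(\ref{complete})}}
Let $T$ be a totally acyclic complex of free modules of finite rank over a Cohen--Macaulay local ring. Suppose that the locus where $T$ is not contractible has an irreducible component of codimension $c$. For $1\leq k\leq c$, any $k+1$ consecutive terms of $T$ include one of rank greater than $\Phi(k)$.
\end{theorem-non}

These results fall short of the Buchsbaum--Eisenbud--Horrocks conjecture: they do not bound each single Betti number, and $\Phi$ is subexponential. The constants have not been optimized, and the bounds have content only for large $k$.

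The proof compares the orders of vanishing of the differentials along divisors over the closed point. If $k+1$ consecutive terms of a resolution have rank at most $b$, the largest elementary divisors of the differentials between them differ by a factor of at most $b$. Hence there is a place where they do not grow by more than a factor $2$ over $d\approx k/\log b$ steps. At that place we follow the identity of $F_j$ through the cohomology of a family of vector bundles whose Hilbert polynomials approach a Chebyshev polynomial. This gives $\log b\gtrsim\sqrt d$.

Several ingredients are borrowed. The vector bundles are the supernatural bundles of D.~Eisenbud and F.-O.~Schreyer \cite{es09}, and testing a free complex against them is the method of \cite{es09} and \cite{ee17}. The Frobenius is used to carry them to singular varieties in \cite{imw23}. Lemma \ref{envelope} is a local form of the orthogonality estimate of \cite{bdpp13}. Chebyshev polynomials play a similar role in estimates for the multiplicity of a zero of a polynomial, see \cite{bek99}.

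\section{Preliminaries}
We isolate the property of resolutions which we need, and we prepare two tools from algebraic geometry.

\begin{notation}
Rings are commutative and Noetherian, and free modules have finite rank. The length of a module is denoted by $\ell$, and $I_s(\partial)$ is the ideal of $s\times s$ minors of a matrix $\partial$. For a sheaf $\GG$ whose cohomology has finite length, we put $h(\GG)=\sum_i\ell(H^i(\GG))$ and $\chi(\GG)=\sum_i(-1)^i\ell(H^i(\GG))$.
\end{notation}

\subsection*{Uniform complexes}

\begin{defn}\label{uniform}
Let $(R,\m)$ be a local ring. A complex of free modules
\[
F_k\xrightarrow{\partial_k}F_{k-1}\to\dots\to F_1\xrightarrow{\partial_1}F_0
\]
is \emph{uniform} if there are positive integers $r_1,\dots,r_k$ such that:
\begin{itemize}
\item[(U1)] the entries of each $\partial_j$ lie in $\m$, and $r_j+r_{j+1}=\rank F_j$ for $0<j<k$;
\item[(U2)] $I_{r_j+1}(\partial_j)=0$, and $I_{r_j}(\partial_j)$ contains a power of $\m$, for all $j$;
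\item[(U3)] for all $j,l$ and every $r_j\times r_j$ minor $\delta$ of $\partial_j$, there is a map $s:F_{l-1}\to F_l$ such that $\partial_l s\partial_l=\delta\partial_l$.
\end{itemize}
\end{defn}

\begin{rmk}
Conditions (U1) and (U2) alone allow ranks which are linear in $\dim R$, by a general position argument in the manner of W.~Bruns \cite{bru76}. Over an infinite field, a high twist of a bundle of rank $r$ on $\PP^{d-1}$ is generated by $r+d-1$ general sections, with a kernel of rank $d-1$. Iterating gives arbitrarily long complexes in $d\geq2$ variables, with terms of rank at most $2d-2$, which satisfy (U1) and (U2).
\end{rmk}

We will verify (U3) by means of Cramer's rule, in the following form.

\begin{lmm}\label{cramer}
Let $\partial:F'\to F$ be a map of free modules with $I_{r+1}(\partial)=0$, and let $\delta$ be an $r\times r$ minor of $\partial$. Then multiplication by $\delta$ on $\coker\partial$ factors through $F$.
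\end{lmm}
\begin{proof}
Let $s:F\to F'$ be the adjugate of the submatrix which defines $\delta$, extended by zeros. Each entry of $\delta\partial-\partial s\partial$ is zero or, up to sign, a minor of size $r+1$. So $\delta-\partial s$ vanishes on the image of $\partial$. It induces a map $\coker\partial\to F$ whose composite with the projection is $\delta$.
\end{proof}

\begin{lmm}\label{reduction}
Suppose that there is a uniform complex over a local ring of dimension greater than $d$. Then there is a uniform complex, with terms of the same ranks, over the local ring at a closed point of a normal projective variety of dimension $d$ over an uncountable algebraically closed field of positive characteristic.
\end{lmm}
\begin{proof}
Uniform complexes are stable under base change along a local homomorphism $R\to R'$ such that $R'/\m R'$ is Artinian. Dividing by the residue characteristic, and then by a suitable prime, we may assume that $R$ contains a field and has dimension $d$. Choose a system of parameters $x_1,\dots,x_d$.

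We use M.~Hochster's finiteness theorem \cite[Theorem 8.4.1]{bh}. It concerns a finite system of polynomial equations over $\mathbb{Z}$ in unknowns $X_1,\dots,X_d,Y_1,\dots,Y_t$. If the system has a solution in a local ring containing a field, with the $X_i$ a system of parameters, then it has such a solution in the localization at a maximal ideal of a domain $L$ of finite type over a finite field.

Being a uniform complex is expressed by such a system. Indeed, the two conditions involving $\m$ say that a fixed power of each entry lies in $(X_1,\dots,X_d)$ and that a fixed power of each $X_i$ lies in $I_{r_j}(\partial_j)$. The other conditions are equations in the entries of the $\partial_j$ and of the maps $s$. We thus obtain a uniform complex at a closed point of $\Spec L$, with $\dim L=d$. Now extend the ground field, take an irreducible component through a point above the given one, and normalize a projective closure of it.
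\end{proof}

\subsection*{Divisors over a point}

\begin{context}\label{geometric}
Let $K$ be an uncountable algebraically closed field of characteristic $p>0$. Let $X$ be a normal projective variety of dimension $d\geq2$ over $K$, let $x\in X$ be a closed point and let $(R,\m)=\OO_{X,x}$.
\end{context}

A \emph{model} is a projective birational morphism $Y\to X$, with $Y$ normal, which is an isomorphism over $X\setminus\{x\}$ and such that $\m\OO_Y=\OO_Y(-Z)$ for a Cartier divisor $Z$. A divisor on $Y$ is \emph{vertical} if it is supported over $x$. The normalized blow-up of a model along a subscheme supported over $x$ is again a model. We use the same letter for a $\mathbb{Q}$-Cartier divisor and for its pullbacks.

\begin{defn}
A Cartier divisor $A$ on a model $Y$ is \emph{ideal} if $\OO_Y(-A)=\mathfrak{a}\OO_Y$ for an $\m$-primary ideal $\mathfrak{a}$. The \emph{$A$-weight} of a vertical prime divisor $\Gamma$ is the nonnegative integer
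\[
\ord_\Gamma(A)\cdot\bigl((-A)^{d-1}\cdot\Gamma\bigr).
\]
The sum of the weights is $e(A)=-(-A)^d$. It is the multiplicity of $\mathfrak{a}$, so it is positive.
\end{defn}

The divisors which we will attach to a complex are not ideal. The next lemma approximates them from above by ideal ones. Its proof follows that of \cite[Theorem 4.1]{bdpp13} and uses two facts about volumes.
\begin{itemize}
\item \emph{Siu's inequality.} If $P$ and $G$ are nef $\mathbb{Q}$-divisors, then $\vol(P-G)\geq P^d-d\,P^{d-1}\cdot G$. See \cite[Theorem 2.2.15 and Example 2.2.33]{laz04}; the proof there does not depend on the characteristic.
\item \emph{Fujita approximation.} Let $D$ be a big Cartier divisor, and let $\nu P_\nu$ be the moving part of $|\nu D|$ on a blow-up which makes its base ideal invertible. Then $\sup_\nu P_\nu^d=\vol(D)$. See \cite[\S11.4]{laz04}, and \cite{tak07} for positive characteristic.
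\end{itemize}

\begin{lmm}\label{envelope}
Let $E\geq Z$ be a vertical $\mathbb{Q}$-Cartier divisor on a model $Y$. Then there are an ideal divisor $A$ on a model over $Y$ and an integer $\nu>0$ such that $\nu E\leq A$, and such that the vertical primes $\Gamma$ with
\[
\nu\ord_\Gamma(E)\geq\tfrac12\ord_\Gamma(A)
\]
have total $A$-weight at least $e(A)/2$.
\end{lmm}
\begin{proof}
Replacing $E$ by a multiple, we may assume that it is Cartier. Choose $c\geq1$ with $E\leq cZ$, and an ample divisor $H_0$ on $X$ such that $\m^c\OO_X(H_0)$ is globally generated. Put $H=2H_0$. Since $H_0-cZ$ is nef, $H-Z$ is nef and $D:=H-E$ is big.

The sections of $\nu D$, viewed as sections of $\OO_X(\nu H)$, have a base ideal $\mathfrak{a}_\nu$ with $\m^{c\nu}\subseteq\mathfrak{a}_\nu\subseteq\m$. Let $A\geq\nu E$ be its divisor on a model over $Y$. Then
\[
P:=P_\nu=H-A/\nu \quad\text{is nef},\qquad N:=D-P=A/\nu-E\quad\text{is effective}.
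\]
Fix an ample divisor $G$ on $Y$ such that $G+D$ and $G-D$ are ample. Each of the nef classes $P$, $G$ and $G+D$ is bounded above by $2G$ in the pseudoeffective order. So their mixed intersection numbers lie between $0$ and $(2G)^d$. For a rational number $0<\varepsilon<1$, the class
\[
P'=(1-\varepsilon)P+\varepsilon(G+D)=P+\varepsilon(G+N)
\]
is nef, and $P'-\varepsilon G=P+\varepsilon N\leq D$. Siu's inequality gives
\[
\vol(D)\geq P'^{\,d}-d\varepsilon\,P'^{\,d-1}\cdot G\geq P^d+d\varepsilon\,P^{d-1}\cdot N-C\varepsilon^2,
\]
where $C$ depends neither on $\nu$ nor on $\varepsilon$. Choosing first $\varepsilon$, and then $\nu$ by Fujita approximation, we obtain $P^{d-1}\cdot N\leq 1/4$.

The divisor $H$ is numerically trivial on vertical divisors. Hence
\[
P^{d-1}\cdot N=\nu^{-d}(-A)^{d-1}\cdot(A-\nu E),\qquad P^d=H^d-\nu^{-d}e(A).
\]
As $P\leq H-Z$ and both are nef, we have $P^d\leq (H-Z)^d=H^d-e(Z)$. So $\nu^{-d}e(A)\geq1$, and therefore
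\[
\sum_\Gamma\ord_\Gamma(A-\nu E)\,\bigl((-A)^{d-1}\cdot\Gamma\bigr)\leq e(A)/4.
\]
All the terms of this sum are nonnegative. A prime with $\nu\ord_\Gamma(E)<\frac12\ord_\Gamma(A)$ contributes at least half of its weight, so these primes have total weight at most $e(A)/2$.
\end{proof}

\subsection*{Reminders on supernatural bundles}

\begin{construction}[{\cite{es09}}]
Put $\PP=\PP^{d-1}_K$. Multiplication of binary linear forms defines a finite flat morphism $\rho:(\PP^1_K)^{d-1}\to\PP$ with $\rho^*\OO(1)=\OO(1,\dots,1)$. For $a=(a_1,\dots,a_{d-1})\in\mathbb{Z}^{d-1}$ consider the vector bundle
\[
\EE(a):=\rho_*\OO(a_1,\dots,a_{d-1}).
\]
We have $\EE(a)\otimes\OO(t)=\EE(a_1+t,\dots,a_{d-1}+t)$. By the K\"unneth formula, $\chi(\EE(a))=\prod(a_i+1)$ and $h(\EE(a))=\prod|a_i+1|$. We also write $\EE(a)$ for the pullback to $\PP_R=\PP\times_K\Spec R$. Let $\xi$ be the generic point of the closed fiber of $\PP_R$, and put $\|a\|=1+\max|a_i|$.
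\end{construction}

\begin{lmm}\label{estimates}
Let $\GG$ be a coherent sheaf on $\PP_R$.
\begin{enumerate}
\item If all the $a_i$ are large enough, then $H^s(\GG\otimes\EE(a))=0$ for $s>0$.
\item If $\GG$ is killed by a power of $\m$ and its stalk at $\xi$ has length $e$, then
\[
h(\GG\otimes\EE(a))\leq e\prod|a_i|+O(\|a\|^{d-2}),\qquad
\chi(\GG\otimes\EE(a))=e\prod a_i+O(\|a\|^{d-2}).
\]
\end{enumerate}
\end{lmm}
\begin{proof}
The cohomology of $\GG\otimes\EE(a)$ is that of $\rho^*\GG\otimes\OO(a)$. For the first point, resolve $\rho^*\GG$ on the left by sums of line bundles. Only the first $d$ terms matter, and their twists by $\OO(a)$ have no higher cohomology when all the $a_i$ are large.

For the second point, $h$ is subadditive and $\chi$ is additive, so we may assume that $\GG$ is a sheaf of rank $e$ on $\PP$. There is an injection $\OO(-t)^e\to\GG$ whose cokernel has support of dimension at most $d-2$, and the assertion is clear for $\OO(-t)^e$. It remains to see that $h(\GG'\otimes\OO(a))=O(\|a\|^s)$ for a sheaf $\GG'$ on $(\PP^1_K)^{d-1}$ with support of dimension at most $s$. This follows by induction on $s$. Indeed, changing $a_i$ by one changes $h$ by at most the cohomology of a twist of the restriction of $\GG'$ to a fixed general fiber of the $i$-th projection.
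\end{proof}

\section{The structure of uniform complexes}

The aim of this section is to show that a long uniform complex over a ring of large dimension has a term of large rank. Until Theorem \ref{main}, we work in Context \ref{geometric} and fix a uniform complex $F_k\to\dots\to F_0$ over $R$ whose terms have rank at most $b$.

The ideals $I_s(\partial_j)$, for $1\leq s\leq r_j$, are $\m$-primary. We only consider models $Y$ on which they all become invertible, and we put $Y_R=Y\times_X\Spec R$. Define a vertical Cartier divisor $E_j$ on $Y$ by
\[
I_{r_j}(\partial_j)\OO_Y=I_{r_j-1}(\partial_j)\OO_Y\cdot\OO_Y(-E_j).
\]
By the next lemma, it is the largest elementary divisor of $\partial_j$.

\begin{lmm}\label{diagonal}
Over each local ring $\OO$ of $Y_R$, the complex is a direct sum of free modules in degrees $0$ and $k$ and of complexes $\OO\xrightarrow{a_{j,i}}\OO$ in degrees $j$ and $j-1$, where $1\leq j\leq k$ and $1\leq i\leq r_j$. Here $a_{j,1}\mid a_{j,2}\mid\dots\mid a_{j,r_j}$, and $a_{j,r_j}$ is an equation of $E_j$. Moreover,
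\begin{equation}\label{comparison}
Z\leq E_l\leq bE_j\qquad\text{for all } j,l.
\end{equation}
\end{lmm}
\begin{proof}
Consider a matrix $\partial$ over the local domain $\OO$ all of whose ideals of minors are principal. If it is nonzero, one of its entries $a$ divides all the others. After row and column operations it is the direct sum of $(a)$ and of a matrix $\partial'$ with entries divisible by $a$, and $I_s(\partial)=aI_{s-1}(\partial')$. By induction, $\partial$ is equivalent to a diagonal matrix in which each entry divides the next.

In particular $F_j=\ker\partial_j\oplus F_j'$, with $F'_j$ free of rank $r_j$. The map $F'_j\to\ker\partial_{j-1}$, where $\ker\partial_0=F_0$, has the same ideals of minors as $\partial_j$. These maps can be diagonalized independently of each other, which gives the decomposition.

We have $Z\leq E_l$ by (U1). Reading the identity $\partial_ls\partial_l=\delta\partial_l$ of (U3) in diagonal form, we see that $a_{l,r_l}$ divides $\delta$. Hence it divides the generator $a_{j,1}\cdots a_{j,r_j}$ of $I_{r_j}(\partial_j)\OO$, and $E_l\leq r_jE_j\leq bE_j$.
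\end{proof}

\begin{construction}\label{unit}
Fix $j$ with $d\leq j\leq k-d$, and a power $q$ of $p$. Raise all the entries of all the $\partial_l$ to the $q$-th power. This gives a new complex with the same terms, which decomposes as in Lemma \ref{diagonal} with $a_{l,i}^q$ in place of $a_{l,i}$. With these differentials, form the complex on $Y_R$
\[
\CC:=(F_{j+d}\to\dots\to F_j)\otimes_R(F_{j-d}^*\to\dots\to F_j^*)\otimes_R\OO_{Y_R},
\]
where both factors sit in homological degrees $d,\dots,0$. Its terms are free, of rank at most $(d+1)b^2$. The identity of $F_j$ is a section $u$ of $\CC_0$, which we view as a morphism $u:\OO_{Y_R}\to\CC$. We write $\HH_l$ for the homology sheaves of $\CC$.
\end{construction}

The following lemma says that $u$ survives, even locally, to the order $qE_j$, and that it vanishes globally to an order at most $d$ times that of the neighboring differentials.

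\begin{lmm}\label{life}
Let $D$ be a Cartier divisor on $Y$ such that $D\geq qE_l$ for $j-d<l\leq j+d$.
\begin{enumerate}
\item The annihilator of the class of $u$ in $\HH_0$ is contained in $\OO(-qE_j)$.
\item The composite $\OO(-dD)\to\OO\xrightarrow{u}\CC$ is zero in the derived category of $Y_R$.
\end{enumerate}
\end{lmm}
\begin{proof}
Locally, Lemma \ref{diagonal} gives a basis of $F_j$ made of vectors $v_1,\dots,v_{r_{j+1}}$, which span the kernel of the outgoing differential, and of vectors $v'_1,\dots,v'_{r_j}$. The sheaf $\HH_0$ is the tensor product of the degree zero homologies of the two factors of $\CC$. In the first, $v_i$ generates a summand $\OO/a_{j+1,i}^q$ and $v'_i$ generates a free summand. In the second, $v_i^*$ generates a free summand and $(v'_i)^*$ generates a summand $\OO/a_{j,i}^q$. Since
\[
u=\sum v_i\otimes v_i^*+\sum v'_i\otimes (v'_i)^*,
\]
the annihilator of its class is $\OO(-qE_{j+1})\cap\OO(-qE_j)$. This proves the first point, and shows that $\OO(-D)$ kills the class of $u$.

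Locally, each factor of $\CC$ is a sum of free modules in degrees $0$ and $d$ and of two-term complexes on which an equation of $D$ is null-homotopic. Therefore $\OO(-D)$ kills $\HH_l$ for $1\leq l\leq d-1$.

Let $\tau_{\geq l}\CC$ be the truncation which keeps the homology in homological degrees at least $l$. We claim that, for $1\leq l\leq d$, the image of $u$ in the hypercohomology group $H^0(Y_R,\CC(lD))$ lifts to $H^0(Y_R,(\tau_{\geq l}\CC)(lD))$. For $l=1$ this holds because the image of $u$ in $\HH_0(D)$ is zero. Given a lift for some $l<d$, consider its image in $H^l(Y_R,\HH_l(lD))$. The map $\HH_l(lD)\to\HH_l((l+1)D)$ is zero. So, after one more twist by $D$, the lift comes from $\tau_{\geq l+1}\CC$. This proves the claim.

The fibers of $Y_R\to\Spec R$ have dimension at most $d-1$, so coherent sheaves on $Y_R$ have no cohomology in degrees $\geq d$. Hence $H^0(Y_R,(\tau_{\geq d}\CC)(dD))=0$, and the second point follows.
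\end{proof}

Let $T_{d-1}$ be the Chebyshev polynomial of degree $d-1$. Its zeros lie in $(-1,1)$, its absolute value is at most $1$ on $[-1,1]$, and it is increasing on $[1,\infty)$. Moreover,
\begin{equation}\label{chebyshev}
T_{d-1}(1+y)\geq\tfrac12\bigl(1+\sqrt{2y}\bigr)^{d-1}\qquad\text{for } y\geq0.
\end{equation}

\begin{prop}\label{key}
Let $d\leq j\leq k-d$, let $A$ be an ideal divisor on $Y$, and let $\beta,\eta>0$ be real numbers. Assume that:
\begin{enumerate}
\item $E_l\leq\beta A$ for $j-d<l\leq j+d$;
\item the set $\Sigma$ of vertical primes $\Gamma$ with $\ord_\Gamma(E_j)\geq\frac{\beta}{4}\ord_\Gamma(A)$ has total $A$-weight at least $\eta\,e(A)$.
\end{enumerate}
Then
\[
\eta\,T_{d-1}\Bigl(1+\frac1{4d}\Bigr)\leq 8d(d+1)b^2.
\]
\end{prop}
\begin{proof}
Write $e=e(A)$. The line bundle $\OO(-A)$ is globally generated on $Y_R$. The closed fiber has dimension $d-1$, so $d$ general sections generate it along that fiber, and hence everywhere. They define a proper morphism
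\[
\psi:Y_R\to\PP_R,\qquad\psi^*\OO(1)=\OO(-A).
\]
The fiber $\psi^{-1}(\xi)$ consists of the generic points of the vertical primes $\Gamma$ which dominate $\PP$. For these, $(-A)^{d-1}\cdot\Gamma$ is the degree of $\Gamma\to\PP$, and for the others it is zero. Thus $\psi$ is finite over a neighborhood of $\xi$. It follows that $\psi_*\OO_A$ has length $e$ at $\xi$ and that the higher direct images of $\OO_A$ vanish at $\xi$.

Let $q$ be a large power of $p$, and put $Q=\lceil q\beta\rceil$. In what follows the implied constants do not depend on $q$. Let $\zeta_1,\dots,\zeta_{d-1}\in(-d,0)$ be the zeros of the polynomial $T_{d-1}(1+2y/d)$, and set
\[
z_i=\lfloor Q\zeta_i\rfloor,\qquad \Pi(t)=\prod_{i=1}^{d-1}(t-z_i).
\]
There is a constant $\gamma>0$, depending only on $d$, such that
\begin{equation}\label{polynomial}
\Pi(t)=\gamma\,Q^{d-1}\,T_{d-1}\Bigl(1+\frac{2t}{dQ}\Bigr)+O(Q^{d-2})\qquad\text{for }-dQ\leq t\leq Q.
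\end{equation}
For $t\in\mathbb{Z}$ consider the vector bundles
\[
\EE_t:=\psi^*\EE(t-z_1,\dots,t-z_{d-1})=\EE_0(-tA).
\]
They form a decreasing chain, with $\EE_t/\EE_{t+1}=\EE_t|_A$. Put $V_t=H^0(Y_R,\EE_t)$, $t_1=\lceil Q/8\rceil$ and $t_2=\lfloor q\beta/4\rfloor$. With $\CC$ and $u$ as in Construction \ref{unit}, let $W$ be the kernel of
\[
V_{t_1}\longrightarrow H^0(Y_R,\CC\otimes\EE_0),\qquad v\mapsto u\otimes v.
\]
We estimate the length of $V_{t_1}/W$ in two ways.

\medskip
\emph{Upper bound.} Apply the second point of Lemma \ref{life} with $D=QA$, and tensor with $\EE_{-dQ}$. We find that $V_{t_1}/W$ embeds in the kernel of
\[
H^0(Y_R,\CC\otimes\EE_0)\to H^0(Y_R,\CC\otimes\EE_{-dQ}).
\]
This kernel is a quotient of $H^{-1}(Y_R,\CC\otimes(\EE_{-dQ}/\EE_0))$. Filter $\CC$ by its terms, which are free, and $\EE_{-dQ}/\EE_0$ by the $\EE_t$. This gives
\[
\ell(V_{t_1}/W)\leq\sum_{t=-dQ}^{-1}\ \sum_{l\geq1}\rank(\CC_l)\,\ell\bigl(H^{l-1}(\EE_t|_A)\bigr)
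\leq(d+1)b^2\sum_{t=-dQ}^{-1}h(\EE_t|_A).
\]
By the Leray spectral sequence and Lemma \ref{estimates}, applied to the fixed sheaves $R^i\psi_*\OO_A$, we have $h(\EE_t|_A)\leq e|\Pi(t)|+O(Q^{d-2})$. In this range the argument of $T_{d-1}$ in (\ref{polynomial}) lies in $[-1,1]$. Hence
\begin{equation}\label{upper}
\ell(V_{t_1}/W)\leq d(d+1)b^2\,e\gamma\,Q^d+O(Q^{d-1}).
\end{equation}

\emph{Lower bound.} Let $A'\subseteq A$ be the closed subscheme defined by the Weil divisor $\sum_{\Gamma\in\Sigma}\ord_\Gamma(A)\Gamma$. Let $V'_t\subseteq V_t$ be the kernel of the restriction to $A'$; it contains $V_{t+1}$.

If $v\in W$, then $u\otimes v$ vanishes in $\HH_0\otimes\EE_0$. By the first point of Lemma \ref{life}, $v$ is a section of $\EE_0(-qE_j)$. As a section of $\EE_0$, it therefore vanishes along each $\Gamma\in\Sigma$ to order at least $t_2\ord_\Gamma(A)$. Thus $W\cap V_t\subseteq V'_t$ for $t_1\leq t<t_2$. Filtering $V_{t_1}/W$ by the images of the $V_t$, we obtain
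\[
\ell(V_{t_1}/W)\geq\sum_{t=t_1}^{t_2-1}\ell(V_t/V'_t).
\]
Let $\GG$ be the image of $\psi_*\OO_{Y_R}\to\psi_*\OO_{A'}$. As $\psi$ is finite near $\xi$, the length of $\GG$ at $\xi$ is the total weight of $\Sigma$, which is at least $\eta e$. For $t\geq t_1$ all the numbers $t-z_i$ are at least $Q/8$. Apply the first point of Lemma \ref{estimates} to $\GG$ and to the kernel of $\psi_*\OO_{Y_R}\to\GG$. For $q$ large, it shows that $V_t/V_t'$ is the module of sections of $\GG\otimes\EE(t-z_1,\dots,t-z_{d-1})$, and that this sheaf has no higher cohomology. By the second point,
\[
\ell(V_t/V'_t)\geq\eta e\,\Pi(t)-O(Q^{d-2})\qquad\text{for }t_1\leq t<t_2.
\]
There are $Q/8+O(1)$ such values of $t$, and for each of them $2t/(dQ)\geq1/(4d)$. Hence
\begin{equation}\label{lower}
\ell(V_{t_1}/W)\geq\frac{\eta}{8}\,T_{d-1}\Bigl(1+\frac1{4d}\Bigr)\,e\gamma\,Q^d-O(Q^{d-1}).
\end{equation}

Compare (\ref{upper}) with (\ref{lower}), divide by $e\gamma Q^d$ and let $q$ tend to infinity.
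\end{proof}

It remains to find a place $j$ where the proposition applies.

\begin{thm}\label{main}
Let $F_k\to\dots\to F_0$, with $k\geq1$, be a uniform complex over a local ring of dimension at least $k$. Then
\[
\max_{0\leq j\leq k}\rank F_j>\Phi(k).
\]
\end{thm}
\begin{proof}
Let $b$ be the largest rank, and put $\lambda=\lceil\log_2(2b)\rceil\geq1$. We show that $k<15000\lambda^3$. This is enough, since $15000<25^3$ and $\lambda<\log_2b+2$.

Suppose that $k\geq15000\lambda^3$, and put
\[
d=3600\lambda^2,\qquad m=(\lambda+1)d+1.
\]
Then $2m\leq k$, and the ring has dimension greater than $d$. By Lemma \ref{reduction} we may place ourselves in Context \ref{geometric}, with this value of $d$. For $1\leq l\leq 2m$ put
\[
w_l=2^{-\lfloor|l-m|/d\rfloor}.
\]
Choose an integer $c>0$ which clears the denominators of the $w_l$, and blow up the ideals $\OO(-cw_lE_l)+\OO(-cw_{l'}E_{l'})$. On the resulting model the divisors $w_lE_l$ are locally totally ordered. Their maximum $E$ is thus a vertical $\mathbb{Q}$-Cartier divisor, and
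\[
\ord_\Gamma(E)=\max_l w_l\ord_\Gamma(E_l)
\]
for every prime divisor $\Gamma$ on every higher model. We have $E\geq E_m\geq Z$. If $|l-m|\geq\lambda d$, then $w_l\leq1/(2b)$, so $w_lE_l\leq E_m$ by (\ref{comparison}). Hence the maximum is always attained at one of the fewer than $2\lambda d$ indices $l$ with $|l-m|<\lambda d$.

Let $A$ and $\nu$ be given by Lemma \ref{envelope}. By the pigeonhole principle there is an index $j$, with $|j-m|<\lambda d$, such that the vertical primes satisfying
\[
\nu w_j\ord_\Gamma(E_j)\geq\tfrac12\ord_\Gamma(A)
\]
have total weight at least $e(A)/(4\lambda d)$. Note that $1\leq j-d$ and $j+d\leq2m$. If $|l-j|\leq d$, then $w_l\geq w_j/2$, and so
\[
E_l\leq\frac{A}{\nu w_l}\leq\frac{2A}{\nu w_j}.
\]
Proposition \ref{key} therefore applies with $\beta=2/(\nu w_j)$ and $\eta=1/(4\lambda d)$. As $b\leq2^{\lambda-1}$, it gives
\[
T_{d-1}\Bigl(1+\frac1{4d}\Bigr)\leq32\lambda d^2(d+1)b^2\leq16\,\lambda\,4^\lambda d^3.
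\]
By (\ref{chebyshev}) the left-hand side is at least $\frac12(1+1/\sqrt{2d})^{d-1}$, which is at least $\frac12\exp(\sqrt d/2)$ because $d\geq3600$. Since $\sqrt d=60\lambda$, we get
\[
\exp(30\lambda)\leq32\cdot60^6\cdot\lambda^7\,4^\lambda.
\]
This is false for $\lambda=1$, where the left-hand side exceeds $10^{13}$ and the right-hand side is less than $6\cdot10^{12}$. When $\lambda$ increases by one, the left-hand side is multiplied by $\exp(30)$ and the right-hand side by at most $2^9$. So it is false for all $\lambda\geq1$, a contradiction.
\end{proof}

\section{The Buchsbaum--Eisenbud--Horrocks problem}

\subsection*{Free resolutions}
We now return to arbitrary local rings. The point to check is that the resolution of a module of finite length is uniform up to the depth of the ring.

\begin{lmm}\label{resolution is uniform}
Let $(R,\m)$ be a local ring with $\depth R\geq g\geq1$, and let $F$ be the minimal free resolution of a nonzero module $M$ of finite length. Then $F_g\to\dots\to F_0$ is uniform.
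\end{lmm}
\begin{proof}
The complex $F$ is split exact on the punctured spectrum. There $\partial_j$ has constant rank $r_j=\rank F_{j-1}-\rank F_{j-2}+\cdots$, and $r_j+r_{j+1}=\rank F_j$. So $I_{r_j}(\partial_j)$ contains a power of $\m$. The ideal $I_{r_j+1}(\partial_j)$ has finite length, and hence is zero because $\depth R>0$.

If $r_j=0$ for some $j\leq g$, then $\partial_j=0$ and $M$ has projective dimension less than $g$. This contradicts the Auslander--Buchsbaum formula. Thus (U1) and (U2) hold.

Put $G_l=\coker\partial_{l+1}$, so that $G_0=M$. We have $H^l_\m(R)=0$ for $l<g$. The exact sequences $0\to G_{l+1}\to F_l\to G_l\to0$ therefore give
\[
H^l_\m(G_l)\simeq H^0_\m(G_0)=M\qquad\text{for }0\leq l<g.
\]
Let $\delta$ be an $r_j\times r_j$ minor of $\partial_j$, where $1\leq j\leq g$. By Lemma \ref{cramer}, multiplication by $\delta$ on $G_{j-1}$ factors through a free module. So $\delta$ kills $H^{j-1}_\m(G_{j-1})\simeq M$. It follows that $\delta=\partial s+s\partial$ on $F$ for some homotopy $s$, and then $\partial_ls\partial_l=\delta\partial_l$ for all $l$. This is (U3).
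\end{proof}

\begin{thm}\label{resolutions}
Let $M$ be a nonzero finitely generated module of grade $g$ over a Noetherian local ring $R$, and let $F$ be a resolution of $M$ by free modules of finite rank. If $0\leq i<i+k\leq g$, then
\[
\max_{i\leq j\leq i+k}\rank F_j>\Phi(k)=\tfrac14\,2^{\sqrt[3]{k}/25}.
\]
\end{thm}
\begin{proof}
Let $\mathfrak{p}$ be a minimal prime of the support of $M$. Then $M_\mathfrak{p}$ is nonzero of finite length, and $\dim R_\mathfrak{p}\geq\depth R_\mathfrak{p}\geq g$. The minimal resolution of $M_\mathfrak{p}$ is a direct summand of $F_\mathfrak{p}$. By Lemma \ref{resolution is uniform}, its part in degrees $i,\dots,i+k$ is uniform. We conclude by Theorem \ref{main}.
\end{proof}

\begin{rmk}
Horrocks asked his question in terms of the ranks $r_j$ of the syzygies of a module of finite length. Since $\rank F_j=r_j+r_{j+1}$, the theorem shows that one of $r_i,\dots,r_{i+k+1}$ exceeds $\Phi(k)/2$.
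\end{rmk}

\subsection*{Objects of categories of singularities}
We first consider the representatives provided by the structure theorem of \cite{pip19}.

\begin{cor}\label{koszul}
Let $B$ be a Noetherian local ring and let $\underline{f}=(f_1,\dots,f_n)$ be a regular sequence. Let $F$ be a $K(B,\underline{f})$-dg module which is free of finite rank over $B$, concentrated in homological degrees $0,\dots,n$, and not acyclic. If $0\leq i<i+k\leq n$, then
\[
\max_{i\leq j\leq i+k}\rank_BF_j>\Phi(k).
\]
\end{cor}
\begin{proof}
The homology of $F$ is killed by $\underline{f}$. Suppose that $\bigoplus_{l>0}H_l(F)$ is nonzero, and let $\mathfrak{p}$ be a minimal prime of its support. Then $\mathfrak{p}$ contains $\underline{f}$, so $\depth B_\mathfrak{p}\geq n$. By the acyclicity lemma of Peskine and Szpiro (see \cite[\S1.4]{bh}), a free complex of length at most the depth of the ring, whose homology in positive degrees has finite length, has no homology in positive degrees. This is a contradiction.

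So $F$ resolves the nonzero module $H_0(F)$, whose grade is at least $n$, and Theorem \ref{resolutions} applies.
\end{proof}

A complex of free modules is \emph{totally acyclic} if it and its dual are both exact. Over a Gorenstein local ring, the homotopy category of such complexes is equivalent to the category of singularities, by a theorem of R.-O.~Buchweitz \cite{buc21}. This covers $\mathbf{Sing}(B,\underline{f})$, up to retracts, when $B$ is regular and $\underline{f}$ is a regular sequence. The following bound does not depend on the ring, and in particular not on the number of equations.

\begin{thm}\label{complete}
Let $T$ be a totally acyclic complex of free modules of finite rank over a Cohen--Macaulay local ring $R$. Suppose that the locus where $T$ is not contractible has an irreducible component of codimension $c$. Then, for every $i\in\mathbb{Z}$ and every $1\leq k\leq c$,
\[
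\max_{i\leq j\leq i+k}\rank T_j>\Phi(k).
\]
\end{thm}
\begin{proof}
Localize at the generic point of the component and remove a contractible summand (see \cite{am02}). We may then assume that $R$ has dimension $c$, that $T$ is nonzero with entries in $\m$, and that $T$ is split exact on the punctured spectrum.

No differential of $T$ is zero. Indeed, if $\partial_j=0$, exactness and Nakayama's lemma give $T_l=0$ for $l\geq j$, and the same argument for the dual gives $T_l=0$ for $l<j$. In particular all the terms are nonzero. This settles the case $k=1$, as $\Phi(1)<1$.

Let $k\geq2$. Then $\depth R\geq2$, so the punctured spectrum is connected, and $\partial_j$ has a constant rank $r_j$ on it. As in the proof of Lemma \ref{resolution is uniform}, $I_{r_j+1}(\partial_j)=0$ and $I_{r_j}(\partial_j)$ contains a power of $\m$. Since $\partial_j\neq0$, we have $r_j>0$. Thus (U1) and (U2) hold.

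If $\delta$ is an $r_j\times r_j$ minor of $\partial_j$, then multiplication by $\delta$ on $\coker\partial_j$ factors through a free module, by Lemma \ref{cramer}. An endomorphism of a totally acyclic complex with this property is null-homotopic: the homotopy is constructed to the left using the exactness of $T$, and to the right using that of its dual. This gives (U3). Hence $T_{i+k}\to\dots\to T_i$ is uniform, and Theorem \ref{main} applies.
\end{proof}

\end{document}
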